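\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remarks}{Remarks}[section]
\newtheorem*{notation}{Main notation}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[Generic finiteness of minimizing orbits]{Generic finiteness of minimizing orbits of Lagrangian systems and Arnold diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
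We consider an arbitrary time-periodic Tonelli Lagrangian on an arbitrary closed manifold, perturbed by a generic $C^r$ potential. We prove that, simultaneously for all cohomology classes and all finite coverings, the orbits of the Ma\~n\'e set have only finitely many different closures. In particular, only finitely many of them lie outside the Aubry set. The non-degeneracy of the Peierls barrier, which variational constructions of Arnold diffusion take as a hypothesis, is therefore generic in any dimension, without normal hyperbolicity and without closeness to an integrable system. We deduce that, generically, diffusion is possible in all directions at every class whose Aubry set does not carry the full homology of space-time. As an application we obtain global diffusion and unbounded orbits for any Tonelli system coupled to a pendulum, where the coupling need not be small. The proof combines a polynomial bound on hitting times of minimizing orbits with the isolation lemma of combinatorial optimization.
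\end{abstract}

\maketitle

\section{Introduction}

Consider a time-periodic Tonelli Lagrangian on a closed manifold $M$. The question behind this paper is what can stop the momenta from drifting. If $M$ is a circle, the answer goes back to Birkhoff: only essential invariant curves can. In higher dimensions invariant tori do not separate the phase space. Arnold \cite{Arnold} showed by an example that orbits can drift between them, and he expected this to be typical.

Variational constructions of such orbits, starting with Mather \cite{Mather93} and Bessi \cite{Bessi}, follow a path of cohomology classes. When the Aubry set of a class contains a torus, the orbit leaves it along a minimizing homoclinic orbit. It can then be steered, provided these homoclinic orbits do not form a large continuum. This non-degeneracy of the minima of the Peierls barrier is a hypothesis in the general theory of Bernard \cite{Bernard}, who leaves its genericity open. It is also the condition (S1) under which Slijep\v{c}evi\'c \cite{Slijepcevic} constructs shadowing invariant measures in two and a half degrees of freedom, and a similar condition enters the extension to general Tonelli Lagrangians proposed there. The difficulty is that it is needed for uncountably many classes at once.

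Cheng and Yan \cite{CY04,CY09} overcame this difficulty when the Aubry sets lie in a two-dimensional normally hyperbolic cylinder. Invariant curves of a twist map are ordered, so the barrier depends in a H\"older way on the enclosed area, and a dimension count applies. The variational proofs of generic diffusion in nearly integrable systems \cite{BKZ,KZ,CX} all reduce to this situation, and constructing the cylinders takes much of their effort. Kaloshin and Zhang \cite[Section 1.2]{KZ} single out the regularity of the barrier beyond twist maps as a main obstacle. Geometric methods \cite{DLS,Treschev,DT,GT,CL} allow cylinders of higher dimension in some cases, but they need normal hyperbolicity and, for those cylinders, a small parameter. The closest result valid for general Lagrangians is due to Bernard and Contreras \cite{BC}, extending Ma\~n\'e \cite{Mane}: generically every class has finitely many ergodic minimizing measures. Invariant measures, however, give no mass to homoclinic orbits.

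We show here that the hypothesis is generic for all Tonelli Lagrangians, in a strong form. We use no information on the structure of the Aubry sets. Instead we prove that, for a typical potential and every class, there is a set of boundedly many points which every minimizing orbit approaches within distance $\rho$ in time $\rho^{-\nu}$. This reduces the barriers of all classes, up to an error of order $\rho$, to polynomially many minimization problems in finite time. A random potential resolves the ties in all of these problems at once.

\subsection{Statements of the main results}
Let $M$ be a closed connected manifold of dimension $n$, with first Betti number $b$. Let $\T=\R/\Z$ and $X=M\times\T$. Our standing assumptions on $L:TM\times\T\to\R$ are:
\begin{description}
\item[(A1)] $L$ is $C^2$, superlinear in the velocity, and has positive definite Hessian in the velocity.
\item[(A2)] The associated Hamiltonian satisfies $|\partial_tH|\le C(1+|H|)$.
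\end{description}
We fix an integer $r\ge2$ and study the Lagrangians
\[
L+\ve V,\qquad V\in C^r(X),\quad \ve>0 .
\]
They again satisfy (A1) and (A2), so their flows are complete.

By a \emph{covering} we mean $\hat X=\hat M\times\R/q\Z\to X$, where $\hat M\to M$ is a finite connected Galois covering and $q\ge1$ is an integer. Its degree is denoted by $d$. For $c\in H^1(M,\R)$ let $\hat\cA(c)\subset\hat\cN(c)$ be the Aubry and Ma\~n\'e sets of the lift of $L+\ve V$, regarded as a $q$-periodic Lagrangian (see Section \ref{s:weak}). We omit the hats when $\hat X=X$. Minimizing homoclinic orbits of $\cA(c)$ appear as orbits of $\hat\cN(c)\setminus\hat\cA(c)$, an idea due to Fathi \cite{Fathi98} and to Contreras and Paternain \cite{CP}.

\begin{thm}\label{t:main1}
There are a number $k_0=k_0(n,b,r)$ and a residual and prevalent$^1$ set $\cG\subset C^r(X)$ such that the following holds for every $V\in\cG$, every $\ve>0$, every $c\in H^1(M,\R)$ and every covering of degree $d$.
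\begin{itemize}
\item[(i)] The orbits of $\hat\cN(c)$, projected to $TM\times\T$, have at most $k_0d^2$ different closures.$^2$
\item[(ii)] The set $\hat\cN(c)\setminus\hat\cA(c)$ consists of at most $k_0d^3$ orbits, and $\hat\cA(c)$ has at most $k_0d^3$ static classes.
\end{itemize}
\end{thm}

To describe the consequences for diffusion we use the forcing relation of Bernard \cite{Bernard}, recalled in Section \ref{s:forcing}. It is an equivalence relation on $H^1(M,\R)$. Within one forcing class, any two Lagrangian graphs are connected by an orbit, and the Mather sets can be visited in any order. The boundaries of the forcing classes are thus the only possible obstacles to drift in this theory.

\begin{thm}\label{t:main2}
Let $V\in\cG$ and $\ve>0$. A class $c$ lies in the interior of its forcing class in each of the following cases.
\begin{itemize}
\item[(i)] The set $\hat\cA(c)$ is disconnected for some covering.
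\item[(ii)] The projection of $\cA(c)$ to $X$ has a neighbourhood $U$ for which the map $H_1(U,\R)\to H_1(X,\R)$ is not onto.$^3$
\end{itemize}
Consequently, every connected set of such classes is contained in a single forcing class.
\end{thm}

Condition (ii) says that the Aubry set is trapped in a resonance. One resonance is enough in any dimension, while a reduction to twist maps needs $n-1$ of them.

We apply this to a class of systems that extends Arnold's example. Let $L_1$ be any Lagrangian satisfying (A1) and (A2) on a closed connected manifold $M_1$, and consider
\begin{equation}\label{e:pendulum}
\tfrac12u_t^2+L_1(v,v_t,t)+\ve W(u,v,t),\qquad u\in\R/2\pi\Z,\quad v\in M_1 .
\end{equation}
We assume only that one half of the circle is cheaper than the other:
\begin{itemize}
\item[(S)] There is $\Delta>0$ such that $W(\pi-u,v,t)-W(u,v,t)\ge\Delta\cos u$ for all $|u|\le\pi/2$ and all $v,t$.
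\end{itemize}
This condition is $C^1$-open. It holds for $W=1-\cos u+f(u,v,t)$ if $\sup|f_u|<2/\pi$, with no restriction on $f_v$ and $f_t$. It also holds for Arnold's potential $(1-\cos u)(1-\mu f(v,t))$ if $\sup|\mu f|<1$. Let $\cG$ be the set given by Theorem \ref{t:main1} for $L=\frac12u_t^2+L_1$.

\begin{thm}\label{t:main3}
Assume that $W\in\cG$ satisfies (S). Then for every $\ve>0$, all the classes $(0,c)$, $c\in H^1(M_1,\R)$, lie in one forcing class of \eqref{e:pendulum}.$^4$ In particular:
\begin{itemize}
\item[(i)] For any sequence $(c_j)_{j\in\Z}$ and any neighbourhoods $U_j$ of the Mather sets of $(0,c_j)$, some orbit visits all the $U_j$ in turn.
\item[(ii)] If $H^1(M_1,\R)\neq0$, some orbit has unbounded velocity.
\item[(iii)] If $M_1=\T^N$, then for any $P,P'\in\R^N$ the momentum $p_v$ of some orbit passes from $P$ to $P'$.
\end{itemize}
\end{thm}

Here $L_1$ may be integrable, and then \eqref{e:pendulum} is a-priori stable as $\ve\to0$. It may also be much more hyperbolic than the pendulum, and then $\{u=u_t=0\}$ is not normally hyperbolic even for $W=1-\cos u$. The finite-time conclusions pass to smooth potentials.$^5$

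\begin{corollary}\label{c:smooth}
Let $M_1=\T^N$. For $W$ in a residual subset of the $C^\infty$ potentials satisfying (S), for every $\ve>0$, and for any non-empty open sets $B,B'\subset\R^N$, the momentum $p_v$ of some orbit of \eqref{e:pendulum} passes from $B$ to $B'$.
\end{corollary}

{\small
\begin{remarks}
(1) Prevalence \cite{HSY} means that the complement of $\cG$ lies in a Borel set all of whose translates are null for one compactly supported probability measure. The measure is constructed in Section \ref{s:hitting}.

\noindent(2) Closures cannot be replaced by orbits, because KAM tori persist. An invariant Lipschitz Lagrangian graph lies in a Ma\~n\'e set. So for $V\in\cG$ no such graph has a wandering open set or a non-constant continuous first integral.

\noindent(3) Mather's mechanism \cite{Mather93}, \cite[0.11]{Bernard} needs no genericity. It moves $c$ only in those directions which vanish near the time-zero slice of the Ma\~n\'e set, so it gives all directions only if this slice carries no homology. In (ii) it suffices that the Aubry set misses one homology class of space-time.

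\noindent(4) For one rotator, (S) covers the Lagrangians of \cite{Slijepcevic} with small coupling, and no analogue of (S1) is assumed. Our generic potentials need not preserve the invariant tori considered there, and we do not estimate the speed of drift.

\noindent(5) We list what is not proved. The number $k_0$ grows with $r$, so we do not obtain Theorem \ref{t:main1} for $r=\infty$, and the method does not apply to analytic potentials. We also do not show that, for an arbitrary $L$, the classes in Theorem \ref{t:main2} form a large connected set. Generic diffusion for every Tonelli Lagrangian on a torus is thus not settled here.
\end{remarks}
}

\subsection{The structure of the proof and notation}
The proof rests on the following elementary fact. It is a continuous version, for several competitors, of the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV}; see also \cite{BV}.

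Let $\Omega$ be a set, and let $f,g_1,\dots,g_m$ be bounded real functions on $\Omega$ with $g_i\ge0$. Put $F=f+\sum_i\lambda_ig_i$, where $\lambda_1,\dots,\lambda_m$ are independent and uniformly distributed in $[0,\ell]$. Given $\theta,h>0$, we call $\omega_1,\dots,\omega_{m+1}\in\Omega$ a \emph{tie} if:
\begin{description}
\item[(B1)] $F(\omega_j)\le\inf_\Omega F+\theta$ for all $j$.
\item[(B2)] For all $i\le m$ we have $g_i(\omega_i)\ge h$, and $g_i(\omega_j)=0$ for $j>i$.
\end{description}

\begin{lemma}\label{l:isolation}
Outside an event of probability at most $(2\theta/(h\ell))^m$ there is no tie.
\end{lemma}

\begin{proof}
Let $\Omega_j=\{g_1=\dots=g_{j-1}=0,\ g_j\ge h\}$ for $j\le m$, and $\Omega_{m+1}=\{g_1=\dots=g_m=0\}$. We may assume that these sets are not empty. The numbers $a_j=\inf_{\Omega_j}F$ depend continuously on $\lambda$. If there is a tie, then
\begin{equation}\label{e:tie}
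|a_j-a_{m+1}|\le\theta\qquad\text{for } j=1,\dots,m.
\end{equation}
Now $a_{m+1}$ is a constant, and $a_j$ depends only on $\lambda_j,\dots,\lambda_m$. Increasing $\lambda_j$ by $x$ increases $a_j$ by at least $hx$. So for fixed $\lambda_{j+1},\dots,\lambda_m$, the $j$-th condition in \eqref{e:tie} confines $\lambda_j$ to an interval of length at most $2\theta/h$. It remains to integrate over $\lambda_1,\lambda_2,\dots,\lambda_m$ in this order.
\end{proof}

We use the lemma twice, each time with $m$ so large that the bound survives a summation over a fine grid of classes. A similar discretization appears in \cite{KH}.

Section \ref{s:weak} collects the facts from weak KAM theory. In Section \ref{s:ladders} we show that many different orbit closures produce a configuration, called a ladder, with the triangular pattern (B2) at some fixed scale $\delta$. In Section \ref{s:hitting} we apply Lemma \ref{l:isolation} at a much smaller scale $\rho$ and obtain the hitting time bound. In Section \ref{s:absence} this bound cuts the orbits of a ladder into finite segments with almost the same endpoints, and Lemma \ref{l:isolation} at scale $\delta$ excludes them. The main theorems are proved in Sections \ref{s:proof1}--\ref{s:proof3}, and the standard a-priori bounds in the Appendix.

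\begin{notation}
We fix a Riemannian metric on $M$ and use the product metric on $X$ and its lift to $\hat X$. Closed forms $\eta_c$ representing $c$ are chosen linearly in $c$. For a curve $\gamma$ in $M$ or $\hat M$ we write $\bar\gamma(t)=(\gamma(t),t)$. The projection $\hat X\to X$ is denoted by $\Pi$. We write $x\ll y$ if $x\le Cy$ with $C$ independent of the scale $\rho$ and of the random coefficients. The exponents are
\begin{equation}\label{e:constants}
m=2b+3,\quad \nu=2(2n+r+3),\quad D=(\nu+1)(b+2)+2(n+1),\quad k_0=(D+1)m^2 .
\end{equation}
\end{notation}

\vspace{2ex}
\centerline{I: FINITENESS OF MINIMIZING ORBITS}

\section{Weak KAM solutions and coverings}\label{s:weak}

In this section we recall the definitions and the known results that we use. Fix $V$, $\ve$, $c$ and a covering. Let $-\alpha$ be the infimum of the mean value of $L+\ve V-\eta_c$ over closed curves in $M$ of integer period. Every such curve has an iterate that lifts to a closed curve in $\hat X$, so $\alpha$ is also the critical value of the lifted system. The normalized action of an absolutely continuous curve $\gamma:[s,t]\to\hat M$ is
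\[
A(\gamma)=\int_s^t\big(L+\ve V-\eta_c+\alpha\big)(\gamma,\dot\gamma,\tau)\,d\tau .
\]
A continuous function $\psi:\hat X\to\R$ is \emph{dominated} if for all such curves
\begin{equation}\label{e:dominated}
\psi(\bar\gamma(t))-\psi(\bar\gamma(s))\le A(\gamma).
\end{equation}
A curve is \emph{calibrated} by $\psi$ if equality holds on all its compact subintervals. It is then a minimizer and solves the Euler--Lagrange equations. We call $\psi$ a \emph{weak KAM solution} if it is dominated and every point of $\hat X$ is the endpoint of a calibrated curve defined on a negative half-line. By a calibrated curve we always mean one calibrated by some weak KAM solution.

The Ma\~n\'e set $\hat\cN(c)\subset T\hat M\times\R/q\Z$ is the union of the orbits calibrated on $\R$ by some solution. The Aubry set $\hat\cA(c)$ is the union of those calibrated by all solutions. Deck transformations of $\hat X$ permute the solutions, and solutions on $X$ lift to solutions on $\hat X$. Hence $\hat\cA(c)$ is invariant under deck transformations and projects into $\cA(c)$.

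The following is standard; see \cite[Sections 3 and 4]{Bernard}, and also \cite{Mather93,Fathi}.

\begin{lemma}\label{l:standard}
\begin{itemize}
\item[(i)] Weak KAM solutions exist. The Aubry set is non-empty and compact, and it is partitioned into compact invariant sets, the static classes.
\item[(ii)] Two orbits calibrated on $\R$ by the same solution coincide if their graphs in $\hat X$ meet.
\item[(iii)] The $\alpha$- and $\omega$-limit sets of every orbit of $\hat\cN(c)$ lie in $\hat\cA(c)$.
\item[(iv)] The Ma\~n\'e set is compact and chain transitive.
\item[(v)] Each point in the projection of $\cA(c)$ to $X$ is the base point of closed curves of positive integer period whose normalized action tends to $0$.
\end{itemize}
\end{lemma}

We also need uniformity in the parameters. The proof is given in the Appendix.

\begin{lemma}\label{l:bounds}
Fix a covering and $R>0$, and assume that $|c|\le R$ and $\|\ve V\|_{C^1}\le R$.
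\begin{itemize}
\item[(i)] There is $K$, independent of $c$ and $\ve V$, such that $|\alpha|\le K$, all minimizers on intervals of length at least $1$ have speed at most $K$, and all weak KAM solutions are $K$-Lipschitz on $\hat X$ and have oscillation at most $K$.
\item[(ii)] If $(V_j,\ve_j,c_j)\to(V,\ve,c)$ and $\gamma_j$ are orbits in the corresponding Ma\~n\'e sets, then a subsequence converges locally uniformly to an orbit in the Ma\~n\'e set of $(V,\ve,c)$.
\end{itemize}
\end{lemma}

\section{Orbit closures and ladders}\label{s:ladders}

In this section we replace the number of orbit closures by a closed condition which potentials can detect. For an orbit $\gamma$ of $\hat\cN(c)$, let $\Lambda(\gamma)$ be the closure of its projection to $TM\times\T$. This compact set is the union of the projected orbit and its projected limit sets.

\begin{defn}
A $(k,\delta)$-\emph{ladder} for $(V,\ve,c)$ consists of orbits $\gamma_1,\dots,\gamma_k$ of $\hat\cN(c)$ and times $t_1,\dots,t_k\in[0,q]$ such that
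\begin{equation}\label{e:ladder}
\dist\big(\Pi\bar\gamma_i(t_i),\Pi\bar\gamma_j(t)\big)\ge4\delta\qquad\text{for all } i<j \text{ and all } t\in\R .
\end{equation}
\end{defn}

\begin{lemma}\label{l:ladder}
If $k$ orbits of $\hat\cN(c)$ have pairwise different sets $\Lambda(\gamma)$, then there is a $(k,\delta)$-ladder for all sufficiently small $\delta>0$.
\end{lemma}

\begin{proof}
Number the orbits so that larger closures come first, that is, $\Lambda(\gamma_i)\not\subset\Lambda(\gamma_j)$ for $i<j$. Let $\Lambda_j\subset X$ be the projection of $\Lambda(\gamma_j)$. We claim that for $i<j$ the point $\Pi\bar\gamma_i(t)$ lies in $\Lambda_j$ for at most countably many $t$.

Suppose first that $\Pi\bar\gamma_i(t)$ lies under a point $\zeta$ of a projected limit set of $\gamma_j$. By Lemma \ref{l:standard}(iii) and the invariance under deck transformations, the lift of $\zeta$ over $\bar\gamma_i(t)$ belongs to $\hat\cA(c)$. Its orbit is calibrated by the solution which calibrates $\gamma_i$, so it equals $\gamma_i$ by Lemma \ref{l:standard}(ii). Thus $\Lambda(\gamma_i)\subset\Lambda(\gamma_j)$, which is impossible.

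The remaining possibility is that $\gamma_i(t)$ and $\gamma_j(t+l)$ have the same projection to $M$ for some $l\in\Z$. For fixed $l$, such times are isolated. Indeed, at an accumulation point the velocities would also agree, the projected orbits would coincide, and so would their closures. This proves the claim.

For each $i$ we can therefore choose $t_i$ with $\Pi\bar\gamma_i(t_i)$ outside the compact set $\bigcup_{j>i}\Lambda_j$. Translating $\gamma_i$ in time by a multiple of $q$ gives $t_i\in[0,q]$, and \eqref{e:ladder} holds for small $\delta$.
\end{proof}

\section{Upper bound on the hitting time}\label{s:hitting}

We now introduce the random potential and prove the main quantitative estimate.

A \emph{scale} is a number $\rho=2^{-j}\le\rho_0$, where $\rho_0\le1$ is small compared with the injectivity radius of $X$. For each scale choose a maximal $\rho$-separated set $Y_\rho\subset X$, so that $|Y_\rho|\ll\rho^{-n-1}$. We treat the sets $Y_\rho$ as disjoint index sets. For $y\in Y_\rho$ choose a smooth $\phi_y:X\to[0,1]$ which equals $1$ within distance $2\rho$ of $y$, vanishes at distance $3\rho$ and beyond, and satisfies $\|\phi_y\|_{C^r}\ll\rho^{-r}$. Given $V_0\in C^r(X)$ and $\kappa>0$, set
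\begin{equation}\label{e:random}
V=V_0+\sum_\rho\sum_{y\in Y_\rho}\lambda_y\phi_y ,
\end{equation}
where the $\lambda_y$ are independent, and $\lambda_y$ is uniformly distributed in $[0,\kappa\rho^{r+1}]$ for $y\in Y_\rho$. At each scale the supports have bounded overlap. The series therefore converges in $C^r$, uniformly in the coefficients. The law of $V-V_0$ has compact support, contained in a ball of radius $O(\kappa)$.

In this section and the next we fix $V_0$, $\kappa$, a covering and $R\ge1$. We call $(\ve,c)$ \emph{admissible} if $1/R\le\ve\le R$ and $|c|\le R$. Let $K$ be a constant from Lemma \ref{l:bounds} valid for all potentials \eqref{e:random} and all admissible parameters. For a curve $\sigma$ in $M$ or $\hat M$ let
\[
g_y(\sigma)=\int\phi_y(\bar\sigma(t))\,dt ,
\]
where $\phi_y$ is lifted if necessary. For a scale $\rho$ we put $T=\rho^{-\nu}$.

\begin{proposition}\label{p:hitting}
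Outside an event of probability $\ll T^{-1/2}$, the following holds. For every admissible $(\ve,c)$ there is a set $Z\subset Y_\rho$ with at most $m$ points, such that for every calibrated curve $\sigma$ on an interval of length $T$, the curve $\Pi\bar\sigma$ comes within distance $3\rho$ of $Z$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of curves in $M$ of speed at most $K$, defined on an interval of length $T$. It does not depend on the random coefficients. Choose a $1/T$-dense set of $\ll T^{b+1}$ admissible parameters $(\ve',c')$, and for each of them put
\[
F(\sigma)=\int\big(L+\ve'V-\eta_{c'}\big)\,dt,\qquad\sigma\in\Omega .
\]
Let $(\ve,c)$ be admissible and within $1/T$ of $(\ve',c')$. On $\Omega$, the functionals $F$ and $A-\alpha T$ then differ by $O(1)$. By \eqref{e:dominated} and Lemma \ref{l:bounds}, we have $A\ge-K$ on $\Omega$, while $A\le K$ on projections of calibrated curves. So these projections satisfy
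\begin{equation}\label{e:near}
F(\sigma)\le\inf_\Omega F+\theta,\qquad\text{with }\theta\ll1 .
\end{equation}

Every point of $X$ is within $\rho$ of $Y_\rho$, so $\sum_{y\in Y_\rho}g_y(\sigma)\ge T$. Hence each $\sigma\in\Omega$ has a point $y\in Y_\rho$ with
\begin{equation}\label{e:heavy}
g_y(\sigma)\ge T/|Y_\rho| .
\end{equation}

Assume that no set $Z$ as in the statement exists for $(\ve,c)$. Take any calibrated $\sigma_1$ and a point $y_1$ satisfying \eqref{e:heavy} for it. If $y_1,\dots,y_{j-1}$ have been chosen and $j\le m+1$, there is by assumption a calibrated $\sigma_j$ with $g_{y_i}(\sigma_j)=0$ for all $i<j$. For $j\le m$ we choose $y_j$ satisfying \eqref{e:heavy} for $\sigma_j$. The points $y_j$ are distinct.

Regard $F$ as an affine function of $\lambda_{y_1},\dots,\lambda_{y_m}$, with slopes $\ve'g_{y_i}$. By \eqref{e:near}, the projections of $\sigma_1,\dots,\sigma_{m+1}$ form a tie, with
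\[
h=\frac{T}{R|Y_\rho|}\gg\rho^{n+1}T,\qquad \ell=\kappa\rho^{r+1}.
\]
We apply Lemma \ref{l:isolation} conditionally on the other coefficients, and sum over $(\ve',c')$ and $y_1,\dots,y_m$. By \eqref{e:constants} the total probability is
\[
\ll T^{b+1}\,\rho^{-(n+1)m}\big(\rho^{n+r+2}\,T\big)^{-m}=T^{\,b+1-m/2}=T^{-1/2}. \qedhere
\]
\end{proof}

The next corollary is not needed later. It shows that Proposition \ref{p:hitting} is a substitute, in all dimensions, for the H\"older regularity used in \cite{CY04,CY09}.

\begin{corollary}
Almost surely, the set of weak KAM solutions on $X$ with admissible parameters and minimum $0$ has finite upper box dimension in $C^0(X)$.
\end{corollary}

\begin{proof}
By the Borel--Cantelli lemma, almost surely the conclusion of Proposition \ref{p:hitting} holds at all small scales. Let $\psi$ be a solution and $Z$ the set associated to its parameters. Define $\psi'(x)=\inf(\psi(y)+A(\sigma))$, where $y\in Z$ and $\sigma$ has speed at most $K$, duration at most $T$, starts within $3\rho$ of $y$ and ends at $x$. By \eqref{e:dominated} we have $\psi'\ge\psi-3K\rho$. A calibrated curve ending at $x$ gives $\psi'\le\psi+3K\rho$. Rounding $(\ve,c,\alpha)$ to precision $\rho/T$, and the values $\psi|_Z$ to precision $\rho$, changes $\psi'$ by $O(\rho)$. The number of possible rounded data, including $Z$, is bounded by a fixed power of $1/\rho$.
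\end{proof}

\section{Absence of long ladders}\label{s:absence}

This section completes the probabilistic part of the argument. We fix a scale $\delta$. Implicit constants may now depend on it.

\begin{proposition}\label{p:absence}
Let $k>k_0d^2$. Almost surely there is no $(k,\delta)$-ladder for any admissible $(\ve,c)$.
\end{proposition}

Let $\rho$ be a second scale, which will tend to $0$. For $\hat y,\hat y'\in\Pi^{-1}(Y_\rho)$ let $\Omega(\hat y,\hat y')$ be the set of curves $\sigma$ in $\hat M$ of speed at most $K$ and duration at most $2T+q+2$, such that $\bar\sigma$ starts within $3\rho$ of $\hat y$ and ends within $3\rho$ of $\hat y'$. We first cut a ladder into curves from one such set.

\begin{lemma}\label{l:cut}
Assume that the conclusion of Proposition \ref{p:hitting} holds, and that there is a $(k,\delta)$-ladder for an admissible $(\ve,c)$. Then there are $\hat y,\hat y'$, curves $\sigma_1,\dots,\sigma_{D+2}$ in $\Omega=\Omega(\hat y,\hat y')$, and distinct $y_1,\dots,y_{D+1}\in Y_\delta$ such that
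\begin{gather}
A(\sigma_j)\le\inf_\Omega A+12K\rho\qquad\text{for all } j,\label{e:cut1}\\
g_{y_i}(\sigma_i)\ge\frac{\delta}{K+1},\qquad g_{y_i}(\sigma_j)=0\quad\text{for } i<j.\label{e:cut2}
\end{gather}
\end{lemma}

\begin{proof}
Let $Z$ be the set from Proposition \ref{p:hitting}. Apply that proposition to each orbit $\gamma_i$ of the ladder on $[-T-1,-1]$ and on $[q+1,q+1+T]$. We obtain an interval containing $[-1,q+1]$ on which $\gamma_i$ belongs to $\Omega(\hat y,\hat y')$ for some $\hat y,\hat y'\in\Pi^{-1}(Z)$. There are at most $(md)^2$ such pairs, and $k>(D+1)(md)^2$. So one pair is shared by $D+2$ of the orbits. We keep these orbits in their original order, renumber them, and denote their restrictions by $\sigma_j$.

Let $\psi_j$ be a solution calibrating $\gamma_j$. It is $K$-Lipschitz, so for every $\sigma\in\Omega$,
\[
A(\sigma_j)\le\psi_j(\hat y')-\psi_j(\hat y)+6K\rho\le A(\sigma)+12K\rho .
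\]
This is \eqref{e:cut1}.

Choose $y_i\in Y_\delta$ within $\delta$ of $\Pi\bar\gamma_i(t_i)$. For a time $\delta/(K+1)$ after $t_i$, the curve $\Pi\bar\sigma_i$ stays within $2\delta$ of $y_i$. For $j>i$, the curve $\Pi\bar\sigma_j$ stays at distance at least $3\delta$ from $y_i$, by \eqref{e:ladder}. This gives \eqref{e:cut2}, which also shows that the $y_i$ are distinct.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:absence}]
The critical value $\alpha$ and the set $Z$ depend on the random potential in a way we do not control. We therefore treat both as additional parameters.

Choose a $\rho/T$-dense set of $\ll(T/\rho)^{b+2}$ triples $(\ve',c',a')$, with $(\ve',c')$ admissible and $|a'|\le K$. For each triple and each pair $\hat y,\hat y'\in\Pi^{-1}(Y_\rho)$ consider
\[
F(\sigma)=\int\big(L+\ve'V-\eta_{c'}+a'\big)\,dt,\qquad\sigma\in\Omega(\hat y,\hat y').
\]
These functionals form a deterministic list of affine functions of the coefficients. The length of the list is $\ll(T/\rho)^{b+2}\rho^{-2(n+1)}=\rho^{-D}$.

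In the situation of Lemma \ref{l:cut}, take a triple within $\rho/T$ of $(\ve,c,\alpha)$. Then $|F-A|\ll\rho$ on $\Omega$. By \eqref{e:cut1} and \eqref{e:cut2}, the curves $\sigma_1,\dots,\sigma_{D+2}$ form a tie for the coefficients $\lambda_{y_1},\dots,\lambda_{y_{D+1}}$, with
\[
\theta\ll\rho,\qquad h=\frac{\delta}{R(K+1)},\qquad \ell=\kappa\delta^{r+1}.
\]
Note that $h$, $\ell$ and the number of choices of $y_1,\dots,y_{D+1}$ do not depend on $\rho$. By Lemma \ref{l:isolation}, applied conditionally on the other coefficients, such a tie occurs for some functional in the list with probability $\ll\rho^{-D}\rho^{D+1}=\rho$.

Adding the exceptional event of Proposition \ref{p:hitting}, we see that ladders occur only on an event of probability $\ll\rho+T^{-1/2}$. As $\rho$ is an arbitrarily small scale, the proposition follows.
\end{proof}

\vspace{2ex}
\centerline{II: PROOFS OF THE MAIN THEOREMS}

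\section{Proof of Theorem \ref{t:main1}}\label{s:proof1}

For a covering of degree $d$, an integer $R\ge1$ and a scale $\delta$, let $\mathcal B(\hat X,R,\delta)$ be the set of $V\in C^r(X)$ which have a $(k_0d^2+1,\delta)$-ladder for some admissible $(\ve,c)$.

This set is closed. Indeed, given $V_j\to V$ in it, we pass to a subsequence along which the parameters, the times $t_i$ and, by Lemma \ref{l:bounds}(ii), the orbits converge. The inequality \eqref{e:ladder} passes to the limit for each $t$.

By Proposition \ref{p:absence}, the potential \eqref{e:random} almost surely avoids $\mathcal B(\hat X,R,\delta)$, whatever $V_0$ and $\kappa$ are. Letting $\kappa\to0$ shows that this set has empty interior. Taking $\kappa=1$ shows that all its translates are null for one compactly supported measure, which does not depend on $\hat X$, $R$ or $\delta$. Since $\pi_1(M)$ is finitely generated, there are countably many coverings. Thus
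\[
\cG=C^r(X)\setminus\bigcup_{\hat X,R,\delta}\mathcal B(\hat X,R,\delta)
\]
is residual and prevalent, and (i) follows from Lemma \ref{l:ladder}.

We deduce (ii). Let $\gamma$ be an orbit of $\hat\cN(c)\setminus\hat\cA(c)$. Its projection does not meet the projection of $\hat\cA(c)$, so by Lemma \ref{l:standard}(iii) it lies in no projected limit set. Hence $\Lambda(\gamma')=\Lambda(\gamma)$ only if $\gamma'$ and $\gamma$ have the same projection. An orbit has at most $d$ lifts, which gives the first bound.

Each static class contains a minimal set. Its projection is again a minimal set, and so is one of the sets $\Lambda(\gamma)$. At most $d$ disjoint sets can project onto the same set, which gives the second bound. \qed

\section{Proof of Theorem \ref{t:main2}}\label{s:forcing}

We first recall the forcing relation \cite[0.6, 0.7]{Bernard}. A \emph{pseudograph} of class $c$ is the set of covectors $(\eta_c)_x+d\psi_x$, where $\psi$ is a semiconcave function on $M$ and $x$ ranges over its points of differentiability. Let $\Phi$ be the period map of the Hamiltonian flow. Two classes \emph{force each other} if there is $N$ with the following property: for every pseudograph $G$ of either class, there is a pseudograph of the other class whose closure lies in $\bigcup_{1\le i\le N}\Phi^i(G)$. We use two results on this equivalence relation.

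\begin{thm}[{Bernard \cite[0.10 and 0.12]{Bernard}}]\label{t:bernard}
Consider a time-periodic Tonelli system with complete flow on a closed connected manifold.
\begin{itemize}
\item[(i)] If $c$ and $c'$ force each other, then any Lagrangian graph of class $c$ is connected by an orbit to any Lagrangian graph of class $c'$. If the classes $c_j$, $j\in\Z$, all force each other and $U_j$ are neighbourhoods of their Mather sets, then some orbit visits the $U_j$ in turn.
\item[(ii)] Assume that $\cA(c)$ has finitely many static classes, and that $\cN(c)\setminus\cA(c)$ is non-empty and consists of finitely many orbits. Then $c$ is in the interior of its forcing class.
\end{itemize}
\end{thm}

The next lemma is essentially contained in \cite[Section 7]{Bernard}.

\begin{lemma}\label{l:descent}
If the lifts of $c$ and $c'$ force each other for the system on $\hat X$, then $c$ and $c'$ force each other.
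\end{lemma}

\begin{proof}
Let $G$ be a pseudograph of class $c$ and $\hat G$ its lift. There is a pseudograph $\hat G'$, given by the lift of $\eta_{c'}$ and a semiconcave $\hat\psi$, whose closure lies in $\bigcup_{1\le i\le N}\Phi^{qi}(\hat G)$. The minimum of $\hat\psi$ over the fibres of $\hat M\to M$ is a semiconcave function $\psi$ on $M$. Suppose that $\psi$ is differentiable at $x$, and let $\hat x$ realize the minimum. The semiconcave function $\hat\psi$ touches the lift of $\psi$ from above at $\hat x$, so it is differentiable there with the same differential. Thus the closure of the pseudograph of $\eta_{c'}$ and $\psi$ lies in the projection of the closure of $\hat G'$, and hence in $\bigcup_{1\le i\le qN}\Phi^i(G)$. The other direction is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
(i) If $\hat\cA(c)$ is disconnected, it is a disjoint union of two non-empty compact sets. Both are invariant, because orbits are connected. So $\hat\cA(c)$ is not chain transitive, and $\hat\cN(c)\neq\hat\cA(c)$ by Lemma \ref{l:standard}(iv). By Theorem \ref{t:main1}(ii), Theorem \ref{t:bernard}(ii) applies to the lifted $q$-periodic system. For $c'$ close to $c$, the lifts of $c$ and $c'$ therefore force each other, and we conclude by Lemma \ref{l:descent}.

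(ii) We reduce this case to (i). The image of $H_1(U,\R)$ is spanned by integer classes. Hence some primitive class $\xi\in H^1(X,\Z)$ vanishes on all loops in $U$. Represent $\xi$ by a continuous map $\Theta:X\to\R/\Z$, which then has a continuous lift $\Theta_U:U\to\R$.

Let $\hat M\to M$ be the covering, of degree one or two, defined by the restriction of $\xi$ mod $2$ to $M$, and let $q=2$. Then $\Theta\circ\Pi$ lifts to $\hat\Theta:\hat X\to\R/2\Z$. On $\Pi^{-1}(U)$ the function $\hat\Theta-\Theta_U\circ\Pi$ is continuous with values in $\Z/2\Z$. Since $\xi$ is primitive, some loop in $X$ has odd degree, and the corresponding deck transformation exchanges the two values. The set $\hat\cA(c)$ is non-empty, lies over $\Pi^{-1}(U)$, and is invariant under deck transformations. So the function takes both values on it, and $\hat\cA(c)$ is disconnected.

Finally, the forcing classes cut any set of classes satisfying (i) or (ii) into relatively open pieces. If the set is connected, there is only one piece.
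\end{proof}

\section{Proofs of Theorem \ref{t:main3} and Corollary \ref{c:smooth}}\label{s:proof3}

We first locate the Aubry sets of \eqref{e:pendulum} by a reflection argument, which needs no genericity.

\begin{lemma}\label{l:fold}
If $W$ satisfies (S), then for every $\ve>0$ and $c\in H^1(M_1,\R)$, the Aubry set of the class $(0,c)$ lies in $\{\cos u\ge0\}$.
\end{lemma}

\begin{proof}
Represent $(0,c)$ by a form on $M_1$. Given a closed curve $\sigma=(u,v)$ of integer period, let $\sigma^*$ be obtained by replacing $u$ with $\pi-u$ whenever $\cos u<0$. This is again a closed curve, with the same $v$ and the same $|u_t|$ almost everywhere. We have $A(\sigma^*)\ge0$ by the definition of $\alpha$. So (S) gives
\begin{equation}\label{e:fold}
A(\sigma)\ge A(\sigma)-A(\sigma^*)\ge\ve\Delta\int\max\{-\cos u,0\}\,dt .
\end{equation}
Suppose that the Aubry set has a point with $\cos u<0$. By Lemma \ref{l:standard}(v) there are closed curves based at its projection with $A(\sigma)\to0$. We may replace them by minimizers with the same endpoints, whose speed is bounded by Lemma \ref{l:bounds}(i). For these curves the right-hand side of \eqref{e:fold} is bounded away from zero, a contradiction.
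\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main3}]
The class of $du$ vanishes on $U=\{u\neq\pi\}$. By Lemma \ref{l:fold}, every class $(0,c)$ therefore satisfies condition (ii) of Theorem \ref{t:main2}. These classes form a connected set, so they lie in one forcing class.

Statement (i) now follows from Theorem \ref{t:bernard}(i). So does (iii), applied to the graphs $\{p_u=0,\ p_v=P\}$ and $\{p_u=0,\ p_v=P'\}$.

For (ii), recall that $\alpha$ is superlinear in $c$ \cite{Mather91}. Along an orbit of the Mather set the normalized action is bounded, and the Lagrangian is bounded below. So the mean speed of this orbit is at least $(\alpha-C)/(C|c|)$, with $C$ independent of $c$. Let $U_j$ be the open set of initial conditions whose forward orbit exceeds the speed $|j|$ at some time. It contains the Mather set of $(0,c_j)$ if $|c_j|$ is large enough, and (i) gives the required orbit.
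\end{proof}

\begin{proof}[Proof of Corollary \ref{c:smooth}]
Fix an integer $R\ge1$ and balls $B,B'$ with rational centres and radii. Let $\mathcal O$ be the set of $W\in C^2$ satisfying (S) for which the conclusion holds for these balls and all $\ve\in[1/R,R]$. It is $C^2$-open, by continuous dependence of finite orbit segments and compactness of $[1/R,R]$. By Theorem \ref{t:main3}(iii), for every finite $r$ it is $C^r$-dense among the $C^r$ potentials satisfying (S). Since smooth functions are $C^r$-dense and $r$ is arbitrary, $\mathcal O\cap C^\infty$ is open and dense among the smooth potentials satisfying (S). We intersect these countably many sets.
\end{proof}

\vspace{2ex}
\centerline{III: APPENDIX}

\section{Appendix: A-priori bounds}

This Appendix contains the proof of Lemma \ref{l:bounds}. All constants are uniform for $|c|\le R$ and $\|\ve V\|_{C^1}\le R$.

\begin{proof}[Proof of Lemma \ref{l:bounds}]
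(i) By (A1), the Lagrangian $L+\ve V-\eta_c$ is bounded below by $|\dot\gamma|-C$, and it is bounded and Lipschitz on sets of bounded velocity. The lower bound and the constant curves give $|\alpha|\le K$.

By Tonelli's theorem, minimizers solve the Euler--Lagrange equations \cite{Mather91}. Comparison with a geodesic shows that a minimizer has bounded action on every interval of length $1$. So its speed is bounded at some time in that interval. By (A2) and the Gronwall lemma, the energy, and hence the speed, is bounded on the whole interval.

Let $\psi$ be a solution and $\gamma$ a calibrated curve ending at $(x,t)$. There is a uniform $s_0>0$ such that $\gamma([t-s_0,t])$ lies well inside one chart of a fixed finite atlas. Let $(x',t')$ be at a small distance $\varrho$ from $(x,t)$. Reparametrizing time affinely and adding a linear term in the chart, we obtain a curve $\gamma'$ from $\bar\gamma(t-s_0)$ to $(x',t')$ whose action differs from that of $\gamma|_{[t-s_0,t]}$ by $O(\varrho)$. Thus
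\[
\psi(x',t')\le\psi(\bar\gamma(t-s_0))+A(\gamma')\le\psi(x,t)+O(\varrho).
\]
So $\psi$ is uniformly Lipschitz. Its oscillation is bounded because $\hat X$ is compact and connected.

(ii) Let $\psi_j$ calibrate $\gamma_j$, with $\min\psi_j=0$. By (i) we may assume that $\psi_j\to\psi$ uniformly, that the critical values converge to a number $a$, and that $\gamma_j\to\gamma$ locally in $C^1$. Calibrated curves ending at any given point also have convergent subsequences. Hence, with $a$ in place of $\alpha$, the function $\psi$ is a weak KAM solution and calibrates $\gamma$. Applying \eqref{e:dominated} to closed curves gives $a\ge\alpha$. Closing up long segments of $\gamma$ at bounded cost gives $a\le\alpha$. So $a=\alpha$, and $\gamma$ lies in the Ma\~n\'e set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arnold} V. I. Arnold, Instability of dynamical systems with several degrees of freedom, \emph{Soviet Math. Dokl.} 5 (1964), 581--585.

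\bibitem{BV} R. Beier and B. V\"ocking, Typical properties of winners and losers in discrete optimization, \emph{SIAM J. Comput.} 35 (2006), 855--881.

\bibitem{Bernard} P. Bernard, The dynamics of pseudographs in convex Hamiltonian systems, \emph{J. Amer. Math. Soc.} 21 (2008), 615--669.

\bibitem{BC} P. Bernard and G. Contreras, A generic property of families of Lagrangian systems, \emph{Ann. of Math.} 167 (2008), 1099--1108.

\bibitem{BKZ} P. Bernard, V. Kaloshin and K. Zhang, Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders, \emph{Acta Math.} 217 (2016), 1--79.

\bibitem{Bessi} U. Bessi, An approach to Arnold's diffusion through the calculus of variations, \emph{Nonlinear Anal.} 26 (1996), 1115--1135.

\bibitem{CL} Q. Chen and R. de la Llave, Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems, arXiv:2103.03847.

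\bibitem{CX} C.-Q. Cheng and J. Xue, Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom, \emph{Sci. China Math.} 66 (2023).

\bibitem{CY04} C.-Q. Cheng and J. Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, \emph{J. Differential Geom.} 67 (2004), 457--517.

\bibitem{CY09} C.-Q. Cheng and J. Yan, Arnold diffusion in Hamiltonian systems: a priori unstable case, \emph{J. Differential Geom.} 82 (2009), 229--277.

\bibitem{CP} G. Contreras and G. Paternain, Connecting orbits between static classes for generic Lagrangian systems, \emph{Topology} 41 (2002), 645--666.

\bibitem{DT} M. Davletshin and D. Treschev, Arnold diffusion in multidimensional a priori unstable Hamiltonian systems, arXiv:1807.07832.

\bibitem{DLS} A. Delshams, R. de la Llave and T. M. Seara, A geometric mechanism for diffusion in Hamiltonian systems overcoming the large gap problem, \emph{Mem. Amer. Math. Soc.} 179 (2006), no. 844.

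\bibitem{Fathi98} A. Fathi, Orbites h\'et\'eroclines et ensemble de Peierls, \emph{C. R. Acad. Sci. Paris} 326 (1998), 1213--1216.

\bibitem{Fathi} A. Fathi, \emph{Weak KAM theorem in Lagrangian dynamics}, lecture notes, 2008.

\bibitem{GT} V. Gelfreich and D. Turaev, Arnold diffusion in a priori chaotic symplectic maps, \emph{Comm. Math. Phys.} 353 (2017), 507--547.

\bibitem{HSY} B. Hunt, T. Sauer and J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992), 217--238.

\bibitem{KH} V. Kaloshin and B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007), 89--170.

\bibitem{KZ} V. Kaloshin and K. Zhang, \emph{Arnold diffusion for smooth systems of two and a half degrees of freedom}, Ann. of Math. Studies 208, 2020; section numbers refer to arXiv:1212.1150.

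\bibitem{Mane} R. Ma\~n\'e, Generic properties and problems of minimizing measures of Lagrangian systems, \emph{Nonlinearity} 9 (1996), 273--310.

\bibitem{Mather91} J. Mather, Action minimizing invariant measures for positive definite Lagrangian systems, \emph{Math. Z.} 207 (1991), 169--207.

\bibitem{Mather93} J. Mather, Variational construction of connecting orbits, \emph{Ann. Inst. Fourier} 43 (1993), 1349--1386.

\bibitem{MVV} K. Mulmuley, U. Vazirani and V. Vazirani, Matching is as easy as matrix inversion, \emph{Combinatorica} 7 (1987), 105--113.

\bibitem{Slijepcevic} S. Slijep\v{c}evi\'c, Variational construction of positive entropy invariant measures of Lagrangian systems and Arnold diffusion, arXiv preprint, June 2016.

\bibitem{Treschev} D. Treschev, Arnold diffusion far from strong resonances in multidimensional a priori unstable Hamiltonian systems, \emph{Nonlinearity} 25 (2012), 2717--2757.

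\end{thebibliography}

\end{document}
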